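\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}{Remark}

\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\bG}{\mathbf G}
\newcommand{\G}{\Gamma}
\newcommand{\g}{\gamma}
\newcommand{\La}{\Lambda}
\newcommand{\Om}{\Omega}
\newcommand{\cK}{\mathcal K}
\newcommand{\cE}{\mathcal E}
\newcommand{\cH}{\mathcal H}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\Lip}{\mathrm{Lip}}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\con}{con}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Rad}{Rad}

\begin{document}

\title[The Margulis-Zimmer Conjecture for uniform arithmetic groups]
{The Margulis-Zimmer Conjecture for uniform arithmetic groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
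\maketitle

A subgroup $\La$ of a group $\G$ is \emph{commensurated} if $\La\cap\g\La\g^{-1}$ has finite index in $\La$ for every $\g\in\G$. Margulis and Zimmer conjectured that the infinite commensurated subgroups of a higher rank $S$-arithmetic group are exactly its infinite $S'$-arithmetic subgroups, $S'\subset S$. This article proves the conjecture for \emph{all uniform} lattices, in every characteristic. Our main concern is with lattices in totally disconnected groups, such as $p$-adic groups and their products.

\begin{theorem}\label{simple}
Let $\G$ be a uniform lattice in an absolutely almost simple group of rank at least two over an arbitrary local field. Then every infinite commensurated subgroup of $\G$ has finite index.
\end{theorem}

By arithmeticity, this is a special case of the following.

\begin{theorem}\label{main}
Let $K$ be a global field and $\bG$ a simply connected, absolutely almost simple, anisotropic group over $K$. Let $S$ be a finite set of places containing the archimedean ones, with $\sum_{v\in S}\mathrm{rank}_{K_v}\bG\geq2$. Let $\G\subset\bG(K)$ be commensurable with $\bG(O_S)$. Then every infinite commensurated subgroup $\La$ of $\G$ is commensurable with $\bG(O_{S'})$, for some $S'\subset S$ containing the archimedean places.
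\end{theorem}

\begin{remark}
The cases of the conjecture settled by Venkataramana \cite{Ven1}, by Shalom and Willis \cite{SW}, and by the three authors together \cite{SVW} all concern non-uniform lattices. The last paper covers every isotropic group over a number field whose archimedean rank is at least two. These proofs rest on unipotent elements. The survey \cite[Problem 7.1]{CM} records that no uniform example was known. The closest result for uniform lattices is due to Fisher, Mj and van Limbeek \cite{FMvL}, who treat the case where $\La$ is \emph{normal} in an $S'$-arithmetic subgroup. Results conditional on the Greenberg-Shalom hypothesis are in \cite{BFMvL}.

Theorem \ref{main} applies, for example, to every lattice in $SL_n(\Q_p)$ and every uniform lattice in $SL_n(\mathbb F_q((t)))$, for $n\geq 3$. It also applies to the Hamilton quaternions of norm one over $\Z[1/pq]$, for distinct odd primes $p,q$, which form a lattice in a product of two trees. In these examples the group of integral points is finite. We do not treat non-uniform lattices or infinite sets $S$.

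As in Margulis' normal subgroup theorem, we show that a certain group has property (T) and is amenable. Here it is an open subgroup of a completion of $\G$. For amenability we study the growth of the index $[\g V:\g V\cap V]$, where $V$ is a compact open subgroup preserved by $\La$. Such an index can grow exponentially when the ambient group is totally disconnected, as the conjugation action of $\G$ on the ambient group shows. So $\La$ has to enter quantitatively. Its elements are shortcuts, along which the index does not grow, and there are exponentially many of them. We show that a typical geodesic in the direction of fastest growth can reach a string of shortcuts by a detour that costs less than the shortcuts save. A cocycle built from contraction groups forbids such a saving.
\end{remark}

Theorem \ref{simple} has the following consequence, to be compared with the results of \cite{SVW} for non-uniform real lattices.

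\begin{theorem}\label{rigidity}
Let $\G$ be as in Theorem \ref{simple}. The image of any homomorphism from $\G$ to a locally compact group is discrete or relatively compact.
\end{theorem}

\section{Generalities on Uniform Arithmetic Groups}

We keep the notation of Theorem \ref{main}. Let $G=\prod G_v$ be the product of those groups $G_v=\bG(K_v)$, $v\in S$, which are not compact. We use the following standard facts \cite{Mar}. The group $\G$ is a finitely generated, Zariski dense, uniform lattice in $G$. It projects densely to each proper subproduct. Its infinite normal subgroups have finite index, so it has no non-trivial homomorphism to $\R$.

Since $\G$ acts properly and cocompactly on a CAT(0) space and is residually finite, it is virtually torsion-free. Passing to a subgroup of finite index, we assume that $\G$ is torsion-free and contained in $\bG(O_S)$.

Put $\Om=\G\backslash G$, with its invariant probability measure. Fix a relatively compact Borel fundamental domain $D$, and define $[g]\in\G$ by $g\in[g]D$. The letter $C$ denotes positive constants that may change from line to line.

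\subsection{Split Tori and Parabolic Subgroups}

For each $v$ choose a maximal split torus $A_v$ and a faithful representation of $G_v$ in which $A_v$ is diagonal. Let $\|\cdot\|$ be the maximum over $v$ of the operator norms, and put $|g|=\log\max(\|g\|,\|g^{-1}\|)$.

Fix simple roots $\alpha_1,\dots,\alpha_r$ of $\prod A_v$, so that $r\geq 2$. For each $j$ choose $a_j$, in the image of a cocharacter of one $A_v$, with $|\alpha_j(a_j)|>1$ and $\alpha_i(a_j)=1$ for $i\neq j$. Let $A^+$ be the monoid generated by the $a_j$. By the Cartan decomposition, $G=\Theta A^+\Theta$ for a compact set $\Theta$.

Let $B$ and $B^-$ be the corresponding opposite minimal parabolic subgroups. For $x\in A^+$, the map $g\mapsto x^{-1}gx$ multiplies Haar measure on $B$ by $e^{-\delta(x)}$ and on $B^-$ by $e^{\delta(x)}$, where $\delta$ is additive and $\delta(a_j)>0$. For every compact neighbourhood $O$ of $1$,
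\begin{equation}\label{volumes}
\vol(O\cap xOx^{-1})\asymp e^{-\delta(x)},\qquad \vol(OxO)\asymp e^{\delta(x)}\qquad(x\in A^+).
\end{equation}

Now let $a=a_i\in G_v$. The $p\in G$ for which $(a^{-n}pa^n)_{n\geq0}$ is bounded form a parabolic subgroup $P=LP_u\supset B$, where $L$ is the centraliser of $a$. Let $Y$ be the unipotent radical of $B^-\cap L$. Let $e^{\delta_L(x)}$ be the factor by which $y\mapsto x^{-1}yx$ multiplies Haar measure on $Y$, and put $\delta_P=\delta-\delta_L$. Then
\begin{equation}\label{signs}
\delta_L(a)=0,\qquad \delta_L(a_j)>0\ \ (j\neq i),\qquad \delta_P(x)\geq C^{-1}|x_v|\ \ (x\in A^+).
\end{equation}
The linear forms invariant under the Weyl group of $L$ form a line. Hence every locally bounded homomorphism $L\to\R$ is proportional to $\delta_P$ on $A^+$.

\subsection{Mixing}

We use property $(\tau)$: \emph{no factor $G_v$ has almost invariant vectors in $L^2_0(\bG(O_S)\backslash G)$.} For factors of rank at least two this is Kazhdan's theorem. In general it is due to Clozel \cite{Clo} over number fields. Over function fields it is due to Mohammadi and Tamam \cite[Theorem 1.2]{MT} for groups without non-standard isogenies. This includes our groups, because anisotropic groups over function fields are of type $A$ \cite{Har}.

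The property passes to $L^2_0(\Om)$, by a known argument (compare \cite[Lemma 3.1]{KM}). View $L^2(\Om)$ as the sections of a Hermitian bundle of rank $n=[\bG(O_S):\G]$ over $\bG(O_S)\backslash G$. If $G_v$ had almost invariant vectors in $L^2_0(\Om)$, then, having no invariant ones, it would have almost invariant orthonormal $(n+1)$-tuples. The pointwise norm of any linear combination of such a tuple is almost invariant, hence close to a constant. By polarisation the pointwise Gram matrix is $L^1$-close to the identity, which is impossible in rank $n$.

Put
\[
\|f\|_\Lip=\sup|f|+\sup_{z\in\Om,\ y\neq1}\frac{|f(zy)-f(z)|}{\|y-1\|}.
\]
This norm is submultiplicative, and translation by $g$ multiplies it by at most $e^{2|g|}$. By the spectral gap, for each $v$ some tensor power of $L^2_0(\Om)$ is a tempered representation of $G_v$ (\cite{Cow}, \cite[Chapter 5]{GN}). This has two standard consequences. First, since $r\geq2$, the group $L$ contains a closed non-amenable subgroup of some factor, so \emph{$L$ has no almost invariant vectors in $L^2_0(\Om)$}. Secondly, by \cite{CHH} and smoothing, there is $\vartheta>0$ with
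\begin{equation}\label{mixing}
\Big|\int f(z)f'(zg)\,dz-\int f\int f'\Big|\leq Ce^{-\vartheta|g|}\|f\|_\Lip\|f'\|_\Lip\qquad(g\in G).
\end{equation}
In particular every $x\neq1$ in $A^+$ is ergodic on $\Om$.

The next lemma is also standard (see \cite{BEG}). We include a proof valid in all characteristics.

\begin{lemma}\label{multiple}
For each $k$ there are $C,\vartheta_1>0$ such that, for all integers $T\geq0$,
\[
\Big|\int\prod_{j=0}^{k-1}f_j(za^{jT})\,dz-\prod_{j}\int f_j\Big|\leq Ce^{-\vartheta_1T}\prod_j\|f_j\|_\Lip .
\]
\end{lemma}

\begin{proof}
Assume all the norms are $1$ and put $f'(z)=\prod_{j\geq1}f_j(za^{(j-1)T})$. Then $|f'(zp)-f'(z)|\leq C\|p-1\|$ for $p\in P$. An element $y$ with $\|y-1\|\leq\eta$ small factors as $y=up$, with $u$ in the unipotent radical opposite to $P$, $p\in P$, and both within $C\eta$ of $1$. Then $a^Tu^{-1}a^{-T}$ is also within $C\eta$ of $1$, and
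\[
\int f_0(z)f'(za^Ty)=\int f_0(za^Tu^{-1}a^{-T})f'(za^T)+O(\eta)=\int f_0(z)f'(za^T)+O(\eta).
\]
Averaging over $y$ against a bump function replaces $f'$ by a function with the same integral and with norm at most $\eta^{-C}$. By \eqref{mixing},
\[
\int f_0(z)f'(za^T)=\int f_0\int f'+O(\eta+\eta^{-C}e^{-\vartheta|a^T|}).
\]
Choose $\eta$ to balance the errors and use induction on $k$.
\end{proof}

\section{A Result on Contraction Groups}\label{contraction}

In this section and the next, $N$ is any second countable, totally disconnected, locally compact group on which $\G$ acts by automorphisms, and $V$ is a compact open subgroup of $N$.

\subsection{Indices}

For subgroups $X$ and $Z$ of $N$, with $X$ open and $Z$ compact, put $\iota(X|Z)=\log[Z:X\cap Z]$. This behaves like a conditional entropy:
\begin{itemize}
\item[(a)] $\iota(X\cap X'|Z)=\iota(X|Z)+\iota(X'|X\cap Z)$.
\item[(b)] If $Z'\subset Z$ then $\iota(X|Z')\leq\iota(X|Z)$, with equality exactly when $Z=Z'(X\cap Z)$.
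\item[(c)] If $Z_j$ decreases to $Z$, then $\iota(X|Z_j)$ decreases to $\iota(X|Z)$.
\end{itemize}

The function $\ell(\g)=\iota(V|\g V)$ is subadditive on $\G$. For $g\in G$ put $V_g=[g]V$, and for $z=\G g$ and $x\in G$ put
\[
\ell(z,x)=\iota(V_g|V_{gx})=\ell([g]^{-1}[gx]).
\]
This is bounded for $x$ in a compact set, and $\ell(z,xy)\leq\ell(z,x)+\ell(zx,y)$. For $x\in A^+$ define
\[
\chi(x)=\lim_{n\to\infty}\frac1n\int\ell(z,x^n)\,dz .
\]
Then $\chi$ is subadditive on $A^+$. By Kingman's theorem, $\ell(z,x^n)/n\to\chi(x)$ almost everywhere.

\subsection{The Contraction Group}

Fix $a=a_i$, with $P$ and $L$ as above. Put
\[
\con(g)=\{u\in N:\ [ga^n]^{-1}u\to1\text{ as }n\to\infty\},\qquad W(g)=\overline{\con(g)}.
\]
The relation $u\in\con(g)$ is Borel, so $W$ is a measurable map to the Chabauty space of closed subgroups of $N$. For $p\in P$ the elements $[ga^n]^{-1}[gpa^n]$, $n\geq0$, lie in a finite set. Hence
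\[
W(\g g)=\g W(g),\qquad W(gp)=W(g)\qquad(\g\in\G,\ p\in P).
\]
With $g$ understood, write $W=W(g)$, $V_n=V_{ga^n}$ and $V_I=\bigcap_{n\in I}V_n$. The group $\con(g)$ lies in the increasing union of the compact groups $V_{[n,\infty)}$. Therefore \emph{$W$ is amenable}.

Write $\E$ for the integral over $\Om$, and put $e=\E\,\iota(V_0|V_{[1,\infty)})$. By (a), (c) and invariance of the measure,
\begin{equation}\label{entropy}
\E\,\iota(V_{[0,n)}|V_{[n,\infty)})=ne,\qquad \E\,\iota(V_{[0,n)}|V_n)=ne+o(n).
\end{equation}

For a single automorphism the next lemma is due to Baumgartner and Willis \cite{BW}. Our proof follows the proof of Pinsker's formula in entropy theory.

\begin{lemma}\label{pinsker}
For almost every $g$ and all $n\geq0$, we have $V_{[n,\infty)}=(\con(g)\cap V_{[n,\infty)})\,V_{[0,\infty)}$.
\end{lemma}

\begin{proof}
Let $V'$ be an open subgroup of $V$, and define $V'_I$ and $e'$ in the same way. Put
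\[
e(j)=\E\,\iota(V_0|V_{[1,\infty)}\cap V'_{[j,\infty)})\qquad(j\geq1).
\]
By (b), $e(j)$ is non-decreasing and at most $e$. Applying (a), (b) and \eqref{entropy}, we get
\begin{align*}
ne'&=\E\,\iota(V_{[0,n)}|V'_{[n,\infty)})+\E\,\iota(V'_{[0,n)}|V_{[0,n)}\cap V'_{[n,\infty)})\\
&\leq \sum_{j=1}^ne(j)+\E\,\iota(V'_{[0,n)}|V_{[0,\infty)})\\
&=\sum_{j=1}^ne(j)+\E\,\iota(V'_{[0,n)}|V_{[n,\infty)})-ne .
\end{align*}
The last expectation is at most $\log[V:V']+\E\,\iota(V'_{[0,n)}|V'_n)=ne'+o(n)$. Hence $e(j)\to e$.

Indices are integers, so almost surely equality holds in (b) for large $j$. This gives $V_{[1,\infty)}\subset X'V_{[0,\infty)}$, where $X'$ is the group $\bigcup_jV'_{[j,\infty)}$. Shifting by powers of $a$ and iterating, we get $V_{[n,\infty)}\subset X'V_{[0,\infty)}$ for all $n$.

Now take a neighbourhood base $V=V^0\supset V^1\supset\cdots$ of compact open subgroups, and put $X^j=\bigcup_nV^j_{[n,\infty)}$. We have shown that $X^j\subset X^{j+1}V^j_{[0,\infty)}$ almost surely. Given $u_0\in V_{[n,\infty)}$, choose inductively $u_{j+1}\in X^{j+1}\cap u_jV^j_{[0,\infty)}$. The compact cosets $u_jV^j_{[0,\infty)}\subset X^j$ are nested. A point of their intersection lies in $\bigcap_j X^j=\con(g)$ and in $u_0V_{[0,\infty)}\subset V_{[n,\infty)}$.
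\end{proof}

\subsection{The Modular Cocycle}

For $z=\G g$ and $p\in P$ put
\[
c(z,p)=\iota(V_g|W\cap V_{gp})-\iota(V_{gp}|W\cap V_g).
\]
This is the logarithm of the ratio of the Haar measures of $W\cap V_{gp}$ and $W\cap V_g$ in $W$. Thus $c(z,pp')=c(z,p)+c(zp,p')$. Moreover $c$ is bounded for $p$ in a compact set, and
\begin{equation}\label{dominated}
c(z,p)\leq\ell(z,p).
\end{equation}

\begin{proposition}\label{drift}
$\int c(z,a)\,dz=\chi(a)$.
\end{proposition}

\begin{proof}
We estimate the two terms of $c(z,a^n)$. By Lemma \ref{pinsker} and (b),
\[
\iota(V_0|W\cap V_n)\geq\iota(V_0|V_{[n,\infty)}).
\]
By (a) and (b),
\[
\iota(V_0|V_n)-\iota(V_0|V_{[n,\infty)})\leq\iota(V_{[0,n)}|V_n)-\iota(V_{[0,n)}|V_{[n,\infty)}).
\]
The right side has mean $o(n)$ by \eqref{entropy}. So the first term has mean $n\chi(a)+o(n)$.

Since $\con(g)$ is dense in $W$, there is a least $\tau(z)\geq1$ such that
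\[
W\cap V_0=(W\cap V_{[0,1]})\,(W\cap V_0\cap V_{[\tau(z),\infty)}).
\]
Put $o_j=\iota(V_n|W\cap V_j)$, so that $o_n=0$. We always have $o_j\leq o_{j+1}+C$. If $\tau(za^j)\leq n-j$, then (b) gives $o_j=\iota(V_n|W\cap V_{[j,j+1]})\leq o_{j+1}$. Hence the second term $o_0$ has mean at most $C\sum_{j=1}^n\vol\{\tau>j\}=o(n)$.
\end{proof}

\begin{proposition}\label{transfer}
There are $\varphi\in L^2(\Om)$ and a locally bounded homomorphism $\psi:P\to\R$ such that, for each $p\in P$,
\[
c(z,p)=\psi(p)+\varphi(z)-\varphi(zp)\quad\text{for almost every }z.
\]
On $A^+$ we have $\psi=\frac{\chi(a)}{\delta(a)}\,\delta_P$.
\end{proposition}

\begin{proof}
Since $L$ has no almost invariant vectors in $L^2_0(\Om)$, it carries a compactly supported probability measure $\nu_0$ whose averaging operator $Q$ has $1-Q$ invertible on $L^2_0(\Om)$. Put $d(z)=\int c(z,y)\,d\nu_0(y)$ and $\varphi=(1-Q)^{-1}(d-\int d)$. Integrating the identity $c(z,a)+c(za,y)=c(z,y)+c(zy,a)$ over $y$ gives
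\[
(1-Q)c(\cdot,a)=d-d(\cdot\,a).
\]
As $Q$ commutes with $a$, the cocycle $c'(z,p)=c(z,p)-\varphi(z)+\varphi(zp)$ satisfies $c'(z,a)=\chi(a)$ almost everywhere, by Proposition \ref{drift}. It follows that
\[
c'(z,p)=c'(za^n,a^{-n}pa^n)\qquad(p\in P).
\]
For $p\in L$ this makes $c'(\cdot,p)$ constant, by ergodicity. For $p\in P_u$ it makes $c'(\cdot,p)$ zero, because $c'(\cdot,p')\to0$ in $L^1$ as $p'\to1$. So $c'(z,p)=\psi(p)$, where $\psi(p)=\int c(z,p)\,dz$. Finally $\psi$ is proportional to $\delta_P$ on $A^+$, and $\delta_P(a)=\delta(a)$.
\end{proof}

In particular, for $p$ in a compact subset of $P$,
\begin{equation}\label{oscillation}
|\varphi(zp)-\varphi(z)|\leq C\quad\text{for almost every }z.
\end{equation}

\section{A Result on the Growth of Indices}

Put $R=\max_j\chi(a_j)/\delta(a_j)$. By subadditivity, $\chi\leq R\delta$ on $A^+$. The following theorem is the main step of the article.

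\begin{theorem}\label{growth}
Let $\La\subset\G$ be a Zariski dense subgroup with $\lambda V=V$ for all $\lambda\in\La$. Suppose that $R>0$ and that the maximum is attained at $a=a_i\in G_v$. Then $\La$ is bounded in $G_v$.
\end{theorem}

We use the notation of Section \ref{contraction} for this $a$, so that $\psi=R\delta_P$ on $A^+$. Fix a compact neighbourhood $O$ of $1$ and a compact set $D_1$ containing $D$, $\Theta O^2$ and $\Theta^{-1}O^2$.

\subsection{Two Counting Estimates}

For $x\in A^+$ put $\G(x)=\G\cap D_1xD_1^{-1}$. By \eqref{volumes}, $\#\G(x)\leq Ce^{\delta(x)}$.

\begin{lemma}\label{counting}
\emph{(1)} Let $1\neq y\in A^+$ and $\epsilon>0$. The number of $\g\in\G(y^n)$ with $\ell(\g)>(\chi(y)+\epsilon)n$ is $o(e^{n\delta(y)})$.

\emph{(2)} For all $x\in A^+$, $\g\in\G$ and $t\in\R$,
\[
\vol\{g\in D:\ gx\in\g D_1,\ |\varphi(\G gx)|>t\}\leq Ce^{-\delta(x)}\vol\{z:|\varphi(z)|>t-C\}.
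\]
In particular $\vol\{g\in D:gx\in\g D_1\}\leq Ce^{-\delta(x)}$.
\end{lemma}

\begin{proof}
(1) For $\g\in\G(y^n)$, the set of $g\in D_1O$ with $gy^n\in\g D_1O$ has volume at least $C^{-1}e^{-n\delta(y)}$, by \eqref{volumes}. On this set $\ell(\G g,y^n)\geq\ell(\g)-C$. These sets have bounded overlap, so the claim follows from Kingman's theorem.

(2) Let $X$ be the set of the products $gx$ in question. Let $m_B$ be a right Haar measure on $B$, and $O_B$ a compact neighbourhood of $1$ in $B$. Then
\[
\vol(X)\,m_B(O_B)=\int_Gm_B\{p\in O_B:\ g'p^{-1}\in X\}\,dg'.
\]
Since $X\subset Dx$, the set in the integrand lies in a right translate of $x^{-1}(D^{-1}D\cap B)x$. So it has measure at most $Ce^{-\delta(x)}$. By \eqref{oscillation} and Fubini's theorem, the integrand vanishes almost everywhere outside $\{g'\in\g D_1O_B:|\varphi(\G g')|>t-C\}$.
\end{proof}

\subsection{Shortcuts}

From now on we suppose that $\La$ is unbounded in $G_v$, and look for a contradiction.

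\begin{lemma}\label{shortcuts}
There is $h>0$ such that, for every large integer $m$, there are $\kappa\in A^+$ and $\La_m\subset\La\cap\Theta\kappa\Theta$ with
\[
|\kappa|\leq Cm,\qquad\delta_P(\kappa)\geq hm,\qquad\#\La_m\geq e^{hm}.
\]
\end{lemma}

\begin{proof}
Take a non-trivial absolutely irreducible representation of $\bG$ over a finite extension of $K_v$. By Burnside's theorem, $\La$ spans the matrix algebra. If the traces of its elements were bounded, $\La$ would therefore be bounded. So some $\lambda_0\in\La$ has an eigenvalue of absolute value greater than one, and $|(\lambda_0^m)_v|\geq C^{-1}m$ for large $m$.

Being Zariski dense and torsion-free, $\La$ contains a free group of rank two \cite{Tits}. Multiply $\lambda_0^m$ by all its words of length at most $\epsilon m$, for a small fixed $\epsilon$. This gives exponentially many $\lambda\in\La$ with $|\lambda|\leq Cm$ and $|\lambda_v|\geq C^{-1}m$. Only $O(m^r)$ elements of $A^+$ occur in their Cartan decompositions. Take the most frequent one, and use \eqref{signs}.
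\end{proof}

For $\lambda\in\La_m$ write $\lambda=u_\lambda\kappa u'_\lambda$ with $u_\lambda,u'_\lambda\in\Theta$. If $g\in u_\lambda(O\cap\kappa O\kappa^{-1})$, then $g\in\Theta O$ and $g\kappa\in\lambda\Theta^{-1}O$. So these sets have bounded overlap, and the image of their union in $\Om$ has measure at least $C^{-1}\#\La_m\,e^{-\delta(\kappa)}$.

Smooth the indicator function of this image at scale $e^{-Cm}$. We obtain $f:\Om\to[0,1]$ with $\|f\|_\Lip\leq e^{Cm}$ and the following two properties:
\begin{equation}\label{mass}
q:=\int f\geq C^{-1}\#\La_m\,e^{-\delta(\kappa)}\geq C^{-1}e^{hm-\delta(\kappa)},
\end{equation}
\begin{equation}\label{support}
f(z)\neq0\ \Longrightarrow\ z=\G g\ \text{ for some }g\in D_1\text{ with }g\kappa\in\La_mD_1 .
\end{equation}

We now fix the parameters. By \eqref{mixing} there is $C_0$ such that
\begin{equation}\label{pair}
\int f(z)f(zy)\,dz\leq2q^2\quad\text{whenever }|y|\geq C_0m .
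\end{equation}
Choose $C_1$ so that $\{y\in Y:|y|<C_0m\}$ has Haar measure at most $e^{C_1m}$. Choose $C_2$ with $C_1m+\delta_L(\kappa)\leq C_2m$. These constants do not depend on $m$. \emph{Fix an integer $k$ with $kh>C_2$.} From here on constants may depend on $k$.

Put $b=\prod_{j\neq i}a_j$. Since $r\geq2$, we have $\delta_L(b)>0$. Let $\rho$ be the least integer with
\begin{equation}\label{rho}
\rho\,\delta_L(b)\geq k(\delta_P(\kappa)-hm)+C_2m .
\end{equation}
Then $\rho\asymp m$. Let $T=C_3m$, where $C_3$ is a large integer independent of $m$, and put
\[
x=b^\rho(\kappa a^T)^k,\qquad F(z)=\prod_{j=0}^{k-1}f\big(zb^\rho(\kappa a^T)^j\big).
\]
Thus $F$ selects the points whose path to $zx$, after the detour $b^\rho$, runs through $k$ shortcuts.

\subsection{The Starting Point is Typical}

Let $\nu$ be normalised Haar measure on a compact neighbourhood of $1$ in $Y$, and put $\overline F(z)=\int F(zy)\,d\nu(y)$.

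\begin{lemma}\label{moment}
If $C_3$ is large enough, then $\int F\geq q^k/2$ and $\|\overline F\|_2\leq Cq^k$ for all large $m$.
\end{lemma}

\begin{proof}
We have $q\geq e^{-Cm}$, and the functions $f(\cdot\,b^\rho\kappa^j)$, $j<k$, have norms at most $e^{Cm}$. These bounds do not involve $C_3$. So the first claim follows from Lemma \ref{multiple}.

Next, $\|\overline F\|_2^2=\iint F(z)F(zy)\,dz\,d\nu'(y)$, where $\nu'$ is a probability measure on $Y$ with bounded density and compact support. Since $y$ commutes with $a$,
\[
F(z)F(zy)=\prod_{j=0}^{k-1}f_j(za^{jT}),\qquad f_j(z)=f(zb^\rho\kappa^j)f(zyb^\rho\kappa^j).
\]
Put $y_j=(b^\rho\kappa^j)^{-1}y\,b^\rho\kappa^j$. For $C_3$ large, Lemma \ref{multiple} gives
\[
\int F(z)F(zy)\,dz\leq q^{2k}+\prod_{j=0}^{k-1}\int f(z)f(zy_j)\,dz .
\]
Let $n(y)\in\{0,\dots,k\}$ be the least $n$ such that $|y_j|\geq C_0m$ for all $n\leq j<k$. Each factor on the right is at most $q$, and by \eqref{pair} those with $j\geq n(y)$ are at most $2q^2$. So the product is at most $2^kq^{2k-n(y)}$.

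If $n(y)=n\geq1$ then $|y_{n-1}|<C_0m$. Therefore
\[
\nu'\{n(y)=n\}\leq C\exp\big(C_1m-\rho\delta_L(b)-(n-1)\delta_L(\kappa)\big).
\]
By \eqref{mass} and \eqref{rho},
\[
q^{-n}\,\nu'\{n(y)=n\}\leq C\exp\big(C_2m-\rho\delta_L(b)+n(\delta_P(\kappa)-hm)\big)\leq C.
\]
Summing over $n$ gives $\|\overline F\|_2^2\leq Cq^{2k}$.
\end{proof}

\subsection{Proof of Theorem \ref{growth}}

Let $\mathbb P$ be the probability measure on $\Om$ with density $F/\int F$. Since $Y\subset P$, we obtain from \eqref{oscillation} and Lemma \ref{moment} that
\begin{equation}\label{start}
\mathbb P\{|\varphi(z)|>t\}\leq 2q^{-k}\int_{\{|\varphi|>t-C\}}\overline F\leq C\vol\{|\varphi|>t-C\}^{1/2}.
\end{equation}

Suppose $F(z)\neq0$, and write $z=\G g$ with $g\in D$. Applying \eqref{support} at each of the $k$ shortcuts, we find
\[
[gx]=\g_0\lambda_1\g_1\cdots\lambda_k\g_k,\qquad \g_0\in\G(b^\rho),\quad\lambda_j\in\La_m,\quad\g_j\in\G(a^T)\ \ (j\geq1).
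\]
As $\ell$ vanishes on $\La$, we have $\ell(z,x)\leq\sum_j\ell(\g_j)$. By \eqref{mass}, the number of possible sequences $(\g_0,\lambda_1,\dots,\g_k)$ is at most
\[
C(\#\La_m)^ke^{\delta(x)-k\delta(\kappa)}\leq Cq^ke^{\delta(x)}.
\]
The density of $\mathbb P$ is at most $2q^{-k}$. So summing Lemma \ref{counting}(2) over all sequences gives
\begin{equation}\label{end}
\mathbb P\{|\varphi(zx)|>t\}\leq C\vol\{|\varphi|>t-C\}.
\end{equation}

Fix $\epsilon>0$. By Lemma \ref{counting}(1), only $o(q^ke^{\delta(x)})$ of the sequences have $\ell(\g_0)>(\chi(b)+\epsilon)\rho$, or $\ell(\g_j)>(\chi(a)+\epsilon)T$ for some $j\geq1$. Each sequence accounts for $\mathbb P$-measure at most $Cq^{-k}e^{-\delta(x)}$. Since $\chi\leq R\delta$, with probability tending to one as $m\to\infty$ we have
\begin{equation}\label{cheap}
\ell(z,x)\leq R\big(\delta(x)-k\delta(\kappa)\big)+\epsilon(\rho+kT).
\end{equation}

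Choose $t$, independent of $m$, so that \eqref{start} and \eqref{end} are both less than $1/3$. For large $m$ there is then a set of points $z$ of positive measure on which \eqref{cheap} holds and $|\varphi(z)|,|\varphi(zx)|\leq t$. At almost all of them, Proposition \ref{transfer} and \eqref{dominated} give
\[
R\delta_P(x)-2t\leq c(z,x)\leq R\big(\delta(x)-k\delta(\kappa)\big)+\epsilon(\rho+kT).
\]
Now $\delta(x)-\delta_P(x)=\rho\delta_L(b)+k\delta_L(\kappa)$, so this says
\[
R\big(k\delta_P(\kappa)-\rho\delta_L(b)\big)\leq2t+\epsilon(\rho+kT).
\]
By the choice of $\rho$, the left side is at least $R\big((kh-C_2)m-\delta_L(b)\big)$. The right side is at most $2t+C\epsilon m$. As $R>0$ and $kh>C_2$, this is false for small $\epsilon$ and large $m$. \qed

\section{A Result on Property (T)}

\subsection{Commensurated Subgroups and a Completion of $\G$}\label{completion}

Let $\La\subset\G$ be infinite and commensurated. The identity component of its Zariski closure is normalised by $\G$, so $\La$ is Zariski dense.

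Since $\G$ is discrete, $\La$ is unbounded in some factor of $G$. It is also unbounded in every archimedean factor $G_v$. Otherwise $\G$ is dense in $G_v$, and the identity component of the closure of $\La$ is a compact normal subgroup of $G_v$. It is then trivial, which makes $\La$ finite.

Let $S'$ consist of the archimedean places and the places at which $\La$ is unbounded. Replacing $\La$ by a subgroup of finite index, we assume $\La\subset\bG(O_{S'})$. We must show that $\La$ has finite index in this group. If the $S'$-rank of $\bG$ is at least two, replace $S$ by $S'$. Otherwise replace $S$ by $S'\cup\{w\}$, for some $w\in S\setminus S'$ with $G_w$ non-compact. Intersecting $\G$ with the new $\bG(O_S)$, we arrive at one of two cases.

\smallskip
\emph{Case I.} $\La$ is unbounded in every factor of $G$.

\emph{Case II.} $G=G_v\times G_w$, the place $w$ is non-archimedean, and $\La$ is unbounded in $G_v$ and bounded in $G_w$.
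\smallskip

Let $H$ be the closure of the image of $\G$ in $\Sym(\G/\La)$ in Case I, and in $\Sym(\G/\La)\times G_w$ in Case II. This is the completion of \cite[Section 3]{SW}, slightly enlarged in Case II. It is second countable, totally disconnected and locally compact. The closure $U$ of $\La$ is a compact open subgroup whose inverse image in $\G$ is $\La$. The modular function of $H$ is trivial on $\G$, so $H$ is unimodular.

\begin{lemma}\label{open}
In Case II the image $\cK$ of $U$ in $G_w$ is open, and $H\to G_w$ is onto.
\end{lemma}

\begin{proof}
Let $Z$ be the finite centre of $G_w$. By \cite[Section 3.2]{CRW}, a continuous injective homomorphism with dense image from a non-discrete locally compact group to $G_w/Z$ is onto. Apply this to the quotient of $H$ by the kernel of $H\to G_w/Z$, which is non-discrete because $\cK$ is compact and infinite. By the open mapping theorem $\cK Z$ is open, and hence so is $\cK$. The image of $H$ in $G_w$ is then open and dense.
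\end{proof}

In Case I put $G'=G$, $\G'=\G$ and $N=H'=H$. In Case II put $G'=G_v$ and $\G'=\G\cap(G_v\times\cK)$; as in \cite{FMvL}, let $N$ be the kernel of $H\to G_w$, and put $H'=NU$.

In both cases $\G'$ is a uniform lattice in $G'$, commensurable with $\bG(O_{S'})$. Its closure in $H$ is the compactly generated open subgroup $H'=\G'U$. Hence \emph{Theorem \ref{main} is equivalent to the compactness of $H'$}.

Fix a relatively compact fundamental domain $D'$ for $\G'$ in $G'$, of volume one. From now on we take $D=D'$ in Case I and $D=D'\times\cK$ in Case II. Then $[g]\in\G'$ for $g\in G'$.

\subsection{Harmonic Cocycles}

Since $H$ is unimodular, a double coset $\La s\La$ contains equally many left and right cosets of $\La$. Each of these left cosets meets each of the right cosets. So they have a common transversal $\Sigma_s$ containing $s$. Let $\mu$ be the normalised sum of the counting measures on $\Sigma_s$ and $\Sigma_s^{-1}$, as $s$ runs over a finite generating set of $\G'$. Then $\mu$ is symmetric and generating, and \emph{its image in $\G'/\La$ is $\La$-invariant}. (Measures with the last property are studied in \cite{BHO}.)

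Let $\pi$ be a unitary representation of $\G'$ on $\cH$. The cocycles $\beta:\G'\to\cH$ form a Hilbert space, with $\|\beta\|^2=\sum\mu(s)\|\beta(s)\|^2$. For the coboundary $\partial\xi(s)=\pi(s)\xi-\xi$ we have
\[
\langle\beta,\partial\xi\rangle=-2\Big\langle\sum\mu(s)\beta(s),\xi\Big\rangle .
\]
So the orthogonal complement of the coboundaries consists of the \emph{harmonic} cocycles, those with $\sum\mu(s)\beta(s)=0$. Let $\cZ(\pi)$ be the closure of the space of cocycles that are bounded on $\La$.

\begin{lemma}\label{harmonic}
\emph{(1)} The harmonic projection of every element of $\cZ(\pi)$ vanishes on $\La$.

\emph{(2)} If $H'$ does not have property (T), then for some continuous unitary representation of $H'$ there is a non-zero harmonic cocycle of $\G'$ vanishing on $\La$.
\end{lemma}

\begin{proof}
(1) A cocycle bounded on $\La$ is cohomologous to one that vanishes on $\La$. So by continuity we may assume $\beta|_\La=0$. Let $\beta'$ be the component of $\beta$ orthogonal to $\partial(\cH^\La)$. It vanishes on $\La$, and $\sum\mu(s)\beta'(s)$ is orthogonal to $\cH^\La$. But $\beta'(s)$ depends only on $s\La$, and $\pi(\lambda)\beta'(s)=\beta'(\lambda s)$. By the choice of $\mu$ the sum lies in $\cH^\La$, so it is zero. Thus $\beta'$ is the harmonic projection of $\beta$.

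(2) By \cite[Theorem 6.1]{Sha}, a compactly generated second countable group without property (T) has a continuous cocycle $\beta$ that is not a limit of coboundaries. We may assume $\beta|_U=0$. If the harmonic projection of $\beta|_{\G'}$ were zero, the proof of (1) would give $\xi_n\in\cH^\La=\cH^U$ with $\partial\xi_n\to\beta$ pointwise on $\G'$. Since $H'=\G'U$, the convergence would be uniform on compact subsets of $H'$, a contradiction.
\end{proof}

\subsection{Harmonic Maps}\label{maps}

Fix a symmetric probability measure $\theta$ on $G'$ with a continuous, compactly supported density that is positive on a generating neighbourhood of $1$. Consider the locally square integrable maps $F:G'\to\cH$ such that
\[
\beta_F(s)=F(sg)-\pi(s)F(g)\qquad(s\in\G')
\]
does not depend on $g$. Then $\beta_F$ is a cocycle. We call $F$ a \emph{section} if $\beta_F=0$. Define the energy
\[
\cE(F)=\int_{D'}\int\|F(gx)-F(g)\|^2\,d\theta(x)\,dg .
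\]
For a compact set $M\subset G'$, some convolution power of $\theta$ has density bounded below on $M^{-1}M$. The triangle inequality then gives
\begin{equation}\label{poincare}
\int_M\int_M\|F(g)-F(g')\|^2\,dg\,dg'\leq C_M\,\cE(F).
\end{equation}
Here, and in the rest of this subsection, \emph{the constants do not depend on $\pi$}.

By \eqref{poincare}, these maps form a Hilbert space modulo constants, with inner product $\cE(\cdot,\cdot)$. If $\int_{D'}F=0$, then $\beta_F(s)=\int_{sD'}F$, so $\|\beta_F\|^2\leq C\cE(F)$. Conversely, a cocycle $\beta$ gives the map $F_\beta(g)=\beta([g])$, whose cocycle is $\beta$, and $\cE(F_\beta)\leq C\|\beta\|^2$. It follows that $F$ is a limit of sections, modulo constants, exactly when $\beta_F$ is a limit of coboundaries.

A map is orthogonal to all sections exactly when $F(g)=\int F(gx)\,d\theta(x)$. We then call it \emph{harmonic}. If $F$ is harmonic and $\beta$ is the harmonic projection of $\beta_F$, the preceding remarks give
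\begin{equation}\label{compare}
\cE(F)=\cE(F,F_\beta),\qquad\|\beta\|^2\leq C\cE(F).
\end{equation}

\subsection{Property (T) for the Completion}

Harmonic forms were used to constrain commensurators by Koberda and Mj \cite{KMj}. In Case II we combine them with the equidistribution of Hecke operators.

\begin{proposition}\label{T}
The group $H'$ has property (T).
\end{proposition}

\begin{proof}
Suppose not, and take $\pi$ and a harmonic cocycle $\beta_0\neq0$ as in Lemma \ref{harmonic}(2).

\emph{Case I.} If $G$ has one factor, then $\G$ has property (T), and so does $H$. Otherwise we use Shalom's theorem \cite[Theorem 4.1]{Sha}. Since $\overline H^1(\G,\pi)\neq0$, it provides a subrepresentation $\pi_1$ that extends continuously to $G$ through one factor $G_v$, with $\overline H^1(G_v,\pi_1)\neq0$. As $\pi_1$ is also a continuous representation of $H$, the vectors with finite $\La$-orbit are dense in it. Since $\La$ is unbounded in $G_v$, they are $G_v$-invariant by the Howe-Moore theorem. So $\pi_1$ is trivial. This is a contradiction, because $G_v$ is perfect.

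\emph{Case II.} Project $F_{\beta_0}$ to the harmonic maps and normalise. We get a harmonic map $F$ with $\cE(F)=1$ and $\beta_F\in\cZ(\pi)$.

For $\g\in\G$ write $\G'\g\G'=\bigsqcup_{i=1}^d\G'\g_i$. Let $\mathsf T_\g f(g)=d^{-1}\sum_if(\g_ig)$ be the Hecke operator on $L^1(\G'\backslash G')$. We have $\G'\backslash G'=\Om/\cK$, and $\mathsf T_\g$ is translation by the $G_w$-component of $\g^{-1}$, followed by averaging over $\cK$. By mixing, $\mathsf T_\g f\to\int f$ weakly as $\g\to\infty$ in $G_w$.

Define $F^\g(g)=d^{-1/2}(F(\g_ig))_i\in\cH^d$. This is a map of the kind considered in \S\ref{maps}, for the representation $\pi^\g$ of $\G'$ obtained from $\pi$ by conjugation and induction. It is harmonic, and
\[
\|F^\g(gx)-F^\g(g)\|^2=\mathsf T_\g e_x(g),\qquad\text{where } e_x(g)=\|F(gx)-F(g)\|^2 .
\]
In particular $\cE(F^\g)=1$. The corresponding operation on cocycles is continuous and preserves coboundaries. It takes a cocycle vanishing on $\La$ to one vanishing on $\La\cap\bigcap_i\g_i^{-1}\La\g_i$, which has finite index in $\La$. Hence $\beta_{F^\g}\in\cZ(\pi^\g)$. By Lemma \ref{harmonic}(1) its harmonic projection $\beta$ vanishes on $\La$.

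By \eqref{compare}, $\|\beta\|\leq C$ and
\[
1=\int_{D'}\int\langle F^\g(gx)-F^\g(g),\beta([gx])\rangle\,d\theta(x)\,dg=\sum_{s\in\Phi}\Big\langle\int\omega_sF^\g,\ \beta(s)\Big\rangle .
\]
Here $\Phi\subset\G'$ is finite, and the $\omega_s$ are bounded, compactly supported real functions on $G'$ with integral zero. Neither $\Phi$ nor the $\omega_s$ depend on $\g$.

Choose $\lambda\neq1$ in $\La\cap\bigcap_{s\in\Phi}s\La s^{-1}$. It fixes each vector $\beta(s)$. Put $\omega_{s,n}(g)=n^{-1}\sum_{j<n}\omega_s(\lambda^{-j}g)$. Then $\int\omega_{s,n}F^\g$ is the average of the vectors $\pi^\g(\lambda^j)\int\omega_sF^\g$. Therefore
\begin{equation}\label{lower}
1\leq C\sum_{s\in\Phi}\Big\|\int\omega_{s,n}F^\g\Big\|\qquad\text{for all }n\text{ and }\g .
\end{equation}

Let $\tilde\pi$ be the representation of $G'$ by right translation on the sections of $\pi$. The formula $J(x)(g)=F(gx)-F(g)$ defines a cocycle $J$ for $\tilde\pi$, with $\|J(x)\|^2=\int e_x$. For $\omega=\omega_{s,n}$, dominated convergence shows that, as $\g\to\infty$ in $G_w$,
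\begin{align*}
\Big\|\int\omega F^\g\Big\|^2&=-\frac12\iint\omega(g)\omega(gx)\,\mathsf T_\g e_x(g)\,dg\,dx\\
&\longrightarrow-\frac12\iint\omega(g)\omega(gx)\|J(x)\|^2\,dg\,dx=\Big\|\int\omega J\Big\|^2 .
\end{align*}
Now $\int\omega_{s,n}J=n^{-1}\sum_{j<n}\tilde\pi(\lambda^j)\int\omega_sJ$. The element $\lambda$ generates an unbounded subgroup of $G'$. By the mean ergodic theorem and Howe-Moore, these averages converge to the projection of $\int\omega_sJ$ onto the $G'$-invariant vectors. That projection is zero, because $J$ projects to a homomorphism and $G'$ is perfect. Letting first $\g$ and then $n$ tend to infinity contradicts \eqref{lower}.
\end{proof}

\section{Proof of Theorem \ref{main} and of Theorem \ref{simple}}

\subsection{Proof of Theorem \ref{main}}

We keep the notation of \S\ref{completion}. Let $\Rad(N)$ be the largest closed amenable normal subgroup of $N$, and put $\overline N=N/\Rad(N)$. This group has no non-trivial closed amenable normal subgroup. The group $H$ acts on it continuously by conjugation, preserving Haar measure. The image $V$ of $U\cap N$ is a compact open subgroup preserved by $\La$. We apply Sections 2 and 3 to $\overline N$ and $V$, and show that $\overline N$ is trivial.

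\smallskip
\emph{Step 1: $R=0$.} Suppose that $R>0$ is attained at $a$. By Theorem \ref{growth} we are in Case II and $a\in G_w$. Then $P\supset G_v$, so $W$ is a $\G$-equivariant measurable map from $G_w/(P\cap G_w)$ to the Chabauty space of $\overline N$.

The group $H$ acts continuously on both spaces and preserves the measure class on the first. Hence the elements of $H$ that commute with $W$ almost everywhere form a closed subgroup. It contains $\G$, so it is all of $H$. Now $N$ is separable and acts trivially on $G_w/(P\cap G_w)$. So $W(g)$ is normal in $\overline N$ for almost every $g$. Being amenable, it is trivial. Thus $c=0$, and $\chi(a)=0$ by Proposition \ref{drift}. This is a contradiction.

\smallskip
\emph{Step 2: $H'$ fixes a non-zero vector in $L^2(\overline N)$.} By Step 1 and the Cartan decomposition, $\int\ell(z,x)\,dz=o(|x|)$ as $x\to\infty$ in $G$.

Let $\sigma$ be the representation of $H$ on $L^2(\overline N)$ by conjugation, and $\xi_0$ the normalised indicator function of $V$. The section $F_0(g)=\sigma([g])\xi_0$ on $G'$ satisfies $\langle F_0(gx),F_0(g)\rangle=e^{-\ell(\G g,x)}$. Let $Q$ be the self-adjoint operator of averaging over $\theta$ on sections. By Jensen's inequality, $\langle Q^nF_0,F_0\rangle\geq e^{-o(n)}$. Taking $n$ odd shows that $1$ is in the spectrum of $Q$. So there are sections $F_j$ of norm one with $\cE(F_j)\to0$. By \eqref{poincare}, the vectors $\xi_j=\int_{D'}F_j$ are almost invariant under $\G'$, and $\|\xi_j\|\to1$.

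Let $u_j=|\xi_j|^2\in L^1(\overline N)$, and let $\bar u_j$ be its average over $U$. For $s\in\G'$, the group $U_s=U\cap sUs^{-1}$ has finite sets of coset representatives coming from $\G'$, both in $U$ and in $sUs^{-1}$. So $\bar u_j$ and $s\bar u_j$ are both asymptotic in $L^1$ to the average of $u_j$ over $U_s$. The vectors $\bar u_j^{1/2}$ are therefore $U$-invariant and almost invariant under $H'=\G'U$. Proposition \ref{T} gives an $H'$-invariant vector $\xi\neq0$.

\smallskip
\emph{Step 3: $\overline N$ is discrete.} Let $\overline N$ act on $L^2(\overline N)$ by left translation. The function $y\mapsto\|y\xi-\xi\|$ is continuous and invariant under conjugation, and it tends to $\sqrt2\|\xi\|$ at infinity. Its zero set is a compact normal subgroup, hence trivial. So the sets $\{y:\|y\xi-\xi\|<\epsilon\}$ form a base of conjugation-invariant neighbourhoods of $1$. One of them lies in $V$ and generates a compact open normal subgroup, which must be trivial.

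\smallskip
\emph{Step 4: conclusion.} The discrete group $\overline N$ is cocompact in the compactly generated group $H'/\Rad(N)$, so it is finitely generated. Hence the kernel of the action of $H$ on $\overline N$ is open. Its inverse image in $\G$ is a normal subgroup containing a subgroup of finite index in $\La$. By the normal subgroup theorem it has finite index in $\G$, and so the kernel has finite index in $H$. Thus the centre of $\overline N$ has finite index. It follows that $\overline N$ is amenable, and therefore trivial.

So $N$ is amenable, and so is $H'=NU$. By Proposition \ref{T}, $H'$ is compact. Hence $[\G':\La]=[H':U]$ is finite. \qed

\subsection{Proof of Theorem \ref{simple}}

We use the arithmeticity theorem (\cite[Chapter IX]{Mar}, \cite{Ven2}). Up to finite index and a finite kernel, $\G$ is a group as in Theorem \ref{main}, where $\bG$ is isotropic at exactly one place of $S$. If $\bG(O_{S'})$ is infinite, then $S'$ contains that place, and $\bG(O_{S'})$ has finite index in $\bG(O_S)$. \qed

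\section{Homomorphisms of Uniform Higher Rank Lattices into Locally Compact Groups}

We prove Theorem \ref{rigidity}, deducing it from Theorem \ref{simple} as in \cite[Section 4]{SVW}. We may assume that the image of $\G$ is dense in the locally compact group $H$. Let $H^0$ be the identity component of $H$, and let $U\subset H$ be the inverse image of a compact open subgroup of $H/H^0$. The inverse image $\La$ of $U$ in $\G$ is commensurated, and its image is dense in $U$. If $\La$ is finite, then $U$ is finite and $H$ is discrete.

Otherwise $\La$ has finite index, so $H/H^0$ is compact. Then $H/\Rad(H)$ has an open subgroup of finite index which is a product of connected, non-compact, centre-free simple Lie groups \cite[Theorem 3.3.3]{BM}. If there were such a factor, a subgroup of finite index in $\G$ would map densely into it. Margulis' superrigidity theorem \cite[Chapter VII]{Mar} excludes this, since it makes every unbounded Zariski dense image of such a lattice in a simple Lie group discrete. So $H$ is amenable. It has property (T) because $\G$ does, and hence it is compact. \qed

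\end{document}
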